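\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\kb}{\overline{\mathbf{k}}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sy}{\mathfrak{S}_3}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}

\title[Noether's problem for $E_7$]{Noether's problem for $E_7$ over arbitrary fields and applications}
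\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Noether's problem for the split simply connected group of type $E_7$ over every field: the field of invariants of three or more copies of the $56$-dimensional representation is purely transcendental. In particular, the classifying space of this group is stably rational. As an application, all of its torsors are parametrised by eleven independent variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the rationality of quotients by the split simply connected group of type $E_7$. Let $G$ be a linear algebraic group over a field $\kk$ and let $U$ be a generically free representation of $G$. Up to purely transcendental extensions, the field of invariants $\kk(U)^G$ depends only on $G$. If it is stably rational, one says that the classifying space $BG$ is stably rational. \emph{Noether's problem} asks whether this is so and, in its strong form, whether $\kk(U)^G$ is rational for a natural choice of $U$. A positive answer implies that the algebraic structures classified by $G$ can be described by independent parameters. We refer to \cite{CTS07} for a survey.

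For split simply connected simple groups, the earlier work is as follows.
\begin{enumerate}
\item The groups $\SL_n$ and $\mathrm{Sp}_{2n}$ have no non-trivial torsors over fields, and their classifying spaces are stably rational. The group $G_2$ and the spin groups of small rank are treated in \cite{CTS07,Mer19,RS20}.
\item Over $\mathbb{C}$, Bogomolov \cite{Bog86} asserted stable rationality for all types other than $E_8$. His argument is known to contain a mistake, which is discussed for spin groups in \cite[\S4]{CTS07} and in the introduction of \cite{RS20}. We know of no complete proof for $E_7$ over any field, and we make no use of \cite{Bog86}.
\item Torsors under $F_4$ and $E_6$ are described by Albert algebras, hence by the Tits constructions. Torsors under $E_7$ come from $E_6\rtimes\mu_4$ in characteristic different from $2$ (see \cite{Gar09}), but this leads to outer forms of $E_6$, which those constructions do not exhaust. Petrov \cite{Pet17} gave a construction of all $E_7$-torsors up to field extensions of odd degree. Garibaldi \cite{Gar06} showed that unramified cohomology of degree $3$ gives no obstruction to stable rationality.
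\end{enumerate}

\subsection*{Rationality of the invariants}
Our main result answers the strong form of the problem for $E_7$, with no restriction on the field or on its characteristic.

\begin{thmA}[cf.\ Theorem~\ref{thm:main}]
Let $\kk$ be a field, let $G$ be the split simply connected group of type $E_7$ over $\kk$, and let $V$ be its $56$-dimensional representation. For every $m\geq 3$, the action of $G$ on $V^{\oplus m}$ is generically free and the field $\kk(V^{\oplus m})^G$ is purely transcendental over $\kk$. In particular, $BG$ is stably rational.
\end{thmA}

The first step replaces $G$ by a subgroup $H$ whose identity component is $(\Spin_8\times\SL_2^3)/\mu_2^2$ and whose group of components is the symmetric group $\Sy$, acting by triality. This is an instance of Katsylo's slice method \cite{Kat83}. The closest earlier work is that of L\"otscher and MacDonald \cite{LM17}, who developed the method over arbitrary fields and applied it to the essential dimension of $E_7$. We claim no novelty for this step, and we include a proof in order to cover all characteristics. The group $H$ acts on a $48$-dimensional summand $W$ of $V$, whose points are six-tuples of octonions. The new part of the argument is the following.

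\begin{thmB}[cf.\ Theorem~\ref{thm:W}]
The action of $H$ on $W$ is generically free, and $\kk(W)^H$ is purely transcendental of degree $11$ over $\kk$.
\end{thmB}

The difficulty is that the six octonions cannot be normalised one after the other, because every step has to respect triality. We first show that on a suitable slice the invariants of $\Spin_8$ satisfy a single quadratic equation. After a substitution, its constant term becomes the classical Fricke polynomial, which relates the traces of three $2\times 2$ matrices. A symmetric change of variables then splits off six linear coordinates. What remains is the fivefold
\[
\xi\xi'=r_1r_2r_3,\qquad uu'=1-r_1-r_2-r_3+\xi+\xi'
\]
with an action of $\Sy\times\Z/2$, and we parametrise its quotient directly. Our choice of $\Spin_8$-invariants was guided by the lists of invariants of vectors and spinors in the literature on supersymmetric gauge theories \cite{CSS97}. No result from there is used.

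\subsection*{Applications}
The essential dimension of $G$ is known to be at most $11$ outside small characteristics \cite{LM17}. We show that eleven \emph{independent} parameters suffice, over any field.

\begin{thmC}[cf.\ Theorem~\ref{thm:generic}]
There is a $G$-torsor over a dense open subset of $\A^{11}_\kk$ such that every $G$-torsor over an infinite field $K\supset\kk$ is its fibre at some $K$-point.
\end{thmC}

It follows that $G$-torsors lift from the residue field of any local $\kk$-algebra, and that they satisfy weak approximation (Corollary~\ref{cor:lift}). We do not treat the adjoint group of type $E_7$, nor the group $E_8$.

\medskip
Section~\ref{s:prelim} collects the facts on slices and on triality that we need. In Section~\ref{s:reduction} we pass from $G$ to $H$. The invariants of the identity component of $H$ are computed in Section~\ref{s:invariants}, and Theorems~A and~B are proved in Section~\ref{s:rationality}. Section~\ref{s:applications} contains the applications to torsors.

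\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
\begin{enumerate}
\item We denote by $\kk$ an arbitrary field and by $\kb$ an algebraic closure. Varieties are geometrically integral, and algebraic groups are smooth and affine.
\item Stabilisers, kernels and preimages are taken in the sense of schemes.
\item An action of an algebraic group $L$ on a variety $X$ is \emph{generically free} if the stabilisers are trivial on a dense open subset. Some dense $L$-stable open subset of $X$ is then an $L$-torsor over a variety with function field $\kk(X)^L$ \cite[Theorem~4.7]{BF03}.
\item The indices $(i,j,l)$ always form a cyclic permutation of $(1,2,3)$. A sum over $i$ runs over these three permutations.
\item We denote by $e_+,e_-$ the standard basis of $\kk^2$.
\end{enumerate}

\subsection{Slices and descent}

\begin{definition}
Let $L$ be a connected algebraic group acting on a smooth variety $X$, and let $N\subset L$ be a smooth closed subgroup. A smooth $N$-stable locally closed subvariety $Y\subset X$ is an \emph{$N$-slice} if the action map $L\times^NY\to X$ is an open immersion.
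\end{definition}

\begin{lemma}\label{lem:slice}
Let $L$, $N$, $X$ be as above, and let $Y\subset X$ be a smooth $N$-stable locally closed subvariety.
\begin{enumerate}
\item\label{sl1} Suppose that for every $y\in Y(\kb)$ the map $\operatorname{Lie}L/\operatorname{Lie}N\to T_yX/T_yY$ is bijective, and that every $g\in L(\kb)$ with $gy\in Y$ lies in $N$. Then $Y$ is an $N$-slice.
\item\label{sl2} If $Y$ is an $N$-slice, then restriction gives an isomorphism $\kk(X)^L\simeq\kk(Y)^N$, and a point of $Y$ has the same stabiliser in $L$ and in $N$.
\item\label{sl3} Let $Y$ be an $N$-slice and let $X'\to X$ be an equivariant morphism from a smooth variety such that the preimage $Y'$ of $Y$ is non-empty. Then $Y'$ is smooth, $N$ permutes its geometric components transitively, and every dense $L$-stable open subset of $X'$ meets $Y'$ in a dense subset. If $Y'$ is geometrically irreducible, it is an $N$-slice of $X'$.
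\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{sl1}, the action map is \'etale and injective on $\kb$-points, so it is an open immersion. Statement \eqref{sl2} is clear for $L\times^NY$. In \eqref{sl3}, the map $L\times^NY'\to X'$ is an open immersion by base change. The assertions follow because $L\times Y'\to L\times^NY'$ is an $N$-torsor over a smooth variety.
\end{proof}

We use two standard consequences of descent.

\begin{lemma}\label{lem:noname}
\begin{enumerate}
\item\label{nn1} Let $L$ act generically freely on $X$, and let $U$ be a representation of $L$. Then $\kk(X\times U)^L$ is purely transcendental over $\kk(X)^L$.
\item\label{nn2} Let a finite group $\Gamma$ act on a purely transcendental extension $F(z_1,\dots,z_n)$ of a field $F$. Suppose that $\Gamma$ preserves $F$, acts faithfully on it, and preserves $Fz_1+\dots+Fz_n$. Then $F(z_1,\dots,z_n)^\Gamma$ is purely transcendental over $F^\Gamma$.
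\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, an equivariant vector bundle on a torsor descends to a vector bundle on the base, which is generically trivial.
\end{proof}

\subsection{Triality}
Let $C$ be the split octonion algebra, written as the algebra of Zorn vector matrices $z=(s,s',v,v')$ with $s,s'\in\kk$ and $v,v'\in\kk^3$. Its norm is $q(z)=ss'-v\cdot v'$, and we write $\langle\ ,\ \rangle$ for the polar form of $q$. Let $C_1,C_2,C_3$ be three copies of $C$. For $z_i=(s_i,s_i',v_i,v_i')\in C_i$, the trace of the product of the $z_i$ is
\begin{equation}\label{eq:t}
\begin{split}
t(z_1,z_2,z_3)={}&s_1s_2s_3+s_1's_2's_3'+\sum_i\bigl(s_i\,v_j\cdot v_l'+s_i'\,v_l\cdot v_j'\bigr)\\
&+\det(v_1',v_2',v_3')-\det(v_1,v_2,v_3).
\end{split}
\end{equation}
We use the principle of triality in the following form (see \cite[\S35]{KMRT98} and, for arbitrary base rings, \cite[\S3]{AG19}).

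\begin{theorem}\label{thm:triality}
The subgroup scheme of $\SO(q)^3$ that preserves $t$ is the split group $\Spin_8$. The $C_i$ are its three $8$-dimensional minuscule representations, and its centre is $\{\varepsilon\in\mu_2^3\mid\varepsilon_1\varepsilon_2\varepsilon_3=1\}$.
\end{theorem}

From now on, juxtaposition does not denote the octonion product. For $z_j\in C_j$ and $z_l\in C_l$, we define $z_jz_l\in C_i$ by
\[
\langle z_i,z_jz_l\rangle=t(z_1,z_2,z_3)\qquad\text{for all }z_i\in C_i .
\]
These products are $\Spin_8$-equivariant. Put $\bar z=(s',s,-v,-v')$. The cyclic shift and the involution
\begin{equation}\label{eq:transp}
(z_1,z_2,z_3)\longmapsto(\bar z_2,\bar z_1,\bar z_3)
\end{equation}
preserve $t$ and permute the three norms. They define an action of $\Sy$ on $C_1\oplus C_2\oplus C_3$ which normalises $\Spin_8$.

Let $D_i\subset C_i$ be the plane $v_i=v_i'=0$. On $D=D_1\oplus D_2\oplus D_3$ we put
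\[
s=s_1s_2s_3,\qquad s'=s_1's_2's_3',\qquad\delta=s-s',
\]
and we let $D^\circ\subset D$ be the open subset $ss'\delta\neq0$. Let $M^\circ\subset\Spin_8$ be the group of the transformations
\begin{equation}\label{eq:M}
(s_i,s_i',v_i,v_i')\longmapsto\Bigl(\frac{\rho_l}{\rho_j}s_i,\ \frac{\rho_j}{\rho_l}s_i',\ \rho_i\,gv_i,\ \rho_i^{-1}\,{}^tg^{-1}v_i'\Bigr),
\end{equation}
where $g\in\GL_3$, $\rho_3=1$ and $\rho_1\rho_2\det g=1$. It is an extension of $\mathbb{G}_m^2$ by $\SL_3$. Let $\iota\in\Spin_8(\kk)$ act on each $C_i$ by $(s,s',v,v')\mapsto(s',s,-v',-v)$, and put $M=M^\circ\rtimes\langle\iota\rangle$.

\begin{lemma}\label{lem:D}
The variety $D^\circ$ is an $M$-slice for the action of $\Spin_8$ on $C_1\oplus C_2\oplus C_3$.
\end{lemma}

\begin{proof}
We work with points over a local $\kk$-algebra. Let $x\in D^\circ$ and $h\in\Spin_8$ be such that $hx\in D^\circ$. We claim that $h\in M$.

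We have $x_jx_l=(s_j's_l',s_js_l,0,0)$. As $\delta$ is a unit, $x_i$ and $x_jx_l$ form a basis of $D_i$. Hence $h$ preserves each $D_i$. An isometry of the hyperbolic plane $D_i$ is diagonal or antidiagonal, and $h$ preserves $t|_D=s+s'$. After multiplying $h$ by an element of $M$, we may therefore assume that $h$ is the identity on $D$.

By \eqref{eq:t}, $h$ now preserves the two pairings $v_j\cdot v_l'$ and $v_l\cdot v_j'$ on $D_j^\perp\times D_l^\perp$, and so it preserves their kernels. Being an isometry, it acts on $D_i^\perp$ by $(v_i,v_i')\mapsto(g_iv_i,{}^tg_i^{-1}v_i')$ for some $g_i\in\GL_3$. The invariance of the pairings gives $g_1=g_2=g_3$, and that of $t$ gives $\det g_1=1$. This proves the claim.

Thus $\Spin_8\times^MD^\circ\to C_1\oplus C_2\oplus C_3$ is a monomorphism. Both sides are smooth of dimension $24$, so it is \'etale, and hence an open immersion.
\end{proof}

\section{Reduction to a subgroup of type $D_4+3A_1$}\label{s:reduction}

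From now on, $G$ is the split simply connected group of type $E_7$ and $V$ is its minuscule representation, which is faithful of dimension $56$.

\subsection{The subgroup $H$}
Let $\Lambda_i\subset\mathbb{R}^4$ be the set of weights of $C_i$, and let $\eta_1,\eta_2,\eta_3$ be an orthogonal basis of $\mathbb{R}^3$ with $\eta_i^2=\frac12$. The root system $E_7$ is realised in $\mathbb{R}^4\oplus\mathbb{R}^3$ by the $24$ roots of $D_4$, the $6$ vectors $\pm2\eta_i$, and the $96$ vectors
\begin{equation}\label{eq:roots}
\lambda\pm\eta_j\pm\eta_l\qquad(\lambda\in\Lambda_i).
\end{equation}
The weights of $V$ are the vectors $\pm\eta_1\pm\eta_2\pm\eta_3$ and the vectors $\lambda\pm\eta_i$ with $\lambda\in\Lambda_i$. As $V$ is minuscule, a non-zero root vector for a root $\rho$ maps the weight line $V_\chi$ onto $V_{\chi+\rho}$ whenever $\chi$ and $\chi+\rho$ are weights.

The first $30$ roots define a subgroup $H^\circ\subset G$ and a central isogeny
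\[
\widetilde H:=\Spin_8\times\SL_2^3\longrightarrow H^\circ .
\]
Decomposing $V$ under the centre of $\Spin_8$, we obtain
\[
V=V_0\oplus W,\qquad V_0=\kk^2\otimes\kk^2\otimes\kk^2,\qquad W=W_1\oplus W_2\oplus W_3,\qquad W_i=C_i\otimes\kk^2,
\]
where only the $i$-th factor $\SL_2$ acts on $W_i$. Indeed, the weights of each summand form a single minuscule orbit. The subgroup scheme
\[
\mu=\{(\varepsilon,\varepsilon)\in\widetilde H\mid\varepsilon\in\mu_2^3,\ \varepsilon_1\varepsilon_2\varepsilon_3=1\}
\]
acts trivially on $V$.

Let $H\subset G$ be the stabiliser of the subspace $V_0$. For $\sigma\in\Sy$, we denote by $\tilde\sigma$ the automorphism of $W=(C_1\oplus C_2\oplus C_3)\otimes\kk^2$ that acts by $\sigma$ on the first tensor factor.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item\label{H1} The group $H$ is smooth with identity component $H^\circ$. It permutes the $W_i$, and this identifies $H/H^\circ$ with $\Sy$. Every component of $H$ has a $\kk$-point.
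\item\label{H2} An element of $H(\kb)$ lying over $\sigma\in\Sy$ acts on $W$ as $h^\circ d\,\tilde\sigma$, where $h^\circ\in H^\circ(\kb)$ and $d$ acts on each $W_i$ by a scalar $d_i\in\kb^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie algebra of $H$ is stable under the maximal torus, and no root vector for \eqref{eq:roots} preserves $V_0$. So $\operatorname{Lie}H=\operatorname{Lie}H^\circ$, and $H$ is smooth with identity component $H^\circ$. In particular, $H$ permutes the $W_i$.

By the conjugacy of maximal tori, $H/H^\circ$ is the stabiliser of $\{\pm\eta_1,\pm\eta_2,\pm\eta_3\}$ in the Weyl group of $E_7$, modulo the Weyl group of $H^\circ$. An automorphism of $D_4$ that preserves each $\Lambda_i$ lies in the Weyl group of $D_4$, so $H/H^\circ\to\Sy$ is injective. Every permutation of the $\Lambda_i$ is induced by an automorphism of $D_4$. Together with the same permutation of the $\eta_i$, this gives an automorphism of $E_7$, which lies in the Weyl group. Finally, elements of the Weyl group lift to $G(\kk)$. This proves \eqref{H1}.

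Let $h\in H(\kb)$ lie over $\sigma$. Then $h\tilde\sigma^{-1}$ normalises the image of $H^\circ$ in $\GL(W)$ and preserves each $W_i$. It thus fixes the Dynkin diagram of this image, and induces an inner automorphism of it. Statement \eqref{H2} follows from Schur's lemma.
\end{proof}

\subsection{Two slices}
Let $T\subset\SL_2^3$ be the diagonal torus. Let $w\in\SL_2^3(\kk)$ be the element whose three components send $e_-$ to $e_+$ and $e_+$ to $-e_-$, and put $N=T\cup Tw$. The next lemma is the classical normal form of a $2\times2\times2$ cube.

\begin{lemma}\label{lem:cube}
The tensors $\alpha e_+^{\otimes3}+\beta e_-^{\otimes3}$ with $\alpha\beta\neq0$ form an $N$-slice for the action of $\SL_2^3$ on $V_0$.
\end{lemma}

\begin{proof}
The six root vectors of $\SL_2^3$ send such a tensor to non-zero multiples of the six other basis vectors. Its contraction with a non-zero linear form on one factor has rank one exactly when the form is a multiple of $e_+^*$ or of $e_-^*$. So an element of $\SL_2^3(\kb)$ that sends it to a tensor of the same shape permutes the two coordinate axes in each factor, necessarily in the same way. We conclude by Lemma~\ref{lem:slice}\eqref{sl1}.
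\end{proof}

\begin{proposition}\label{prop:E7slice}
Some dense open subset $Y\subset V_0^{\oplus2}$ is an $H$-slice for the action of $G$ on $V^{\oplus2}$.
\end{proposition}

\begin{proof}
For $y\in V_0^{\oplus2}$, the map $\operatorname{Lie}G/\operatorname{Lie}H\to W^{\oplus2}$ is a direct sum of $4\times4$ blocks, indexed by the weights $\lambda\in\Lambda_1\cup\Lambda_2\cup\Lambda_3$. Up to non-zero constants, the sixteen entries of each block are the sixteen coordinates of $y$, each occurring once. So the map is bijective for general $y$.

By Lemma~\ref{lem:cube}, the stabiliser of $y=(y_1,y_2)$ in $\SL_2^3$ is finite when $y_1=e_+^{\otimes3}+e_-^{\otimes3}$ and no coordinate of $y_2$ vanishes. Hence it is finite for general $y$. Let $Y$ be the $H$-stable dense open subset on which both properties hold.

The morphism $G\times^HY\to V^{\oplus2}$ is \'etale, so it has finite fibres. For $y\in Y(\kb)$, the reduced identity component of the stabiliser of $y$ in $G$ therefore lies in $H$, and so it equals $\Spin_8$. Its fixed subspace in $V$ is $V_0$. Consequently, if $y$ and $gy$ both lie in $Y$, then $gV_0=V_0$, that is, $g\in H$. Lemma~\ref{lem:slice}\eqref{sl1} applies.
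\end{proof}

\section{Invariants of six octonions}\label{s:invariants}

In this section we compute $\kk(W)^{H^\circ}$. We write a point of $W$ as $\sum_i(x_i\otimes e_++y_i\otimes e_-)$ with $x_i,y_i\in C_i$. The element $w$ acts by $(x_i,y_i)\mapsto(y_i,-x_i)$.

\subsection{The slice $\Sigma$}
The eight values $t(z_1,z_2,z_3)$ with $z_i\in\{x_i,y_i\}$ define a morphism $W\to V_0$, which is $\SL_2^3$-equivariant and $\Spin_8$-invariant. Let $\Sigma\subset W$ be the preimage of the slice of Lemma~\ref{lem:cube}. It is defined by the vanishing of the six mixed values and by the invertibility of
\[
\alpha=t(x_1,x_2,x_3),\qquad\beta=t(y_1,y_2,y_3).
\]

\begin{lemma}\label{lem:Sigma}
The scheme $\Sigma$ is a $(\Spin_8\times N)$-slice for the action of $\widetilde H$ on $W$.
\end{lemma}

\begin{proof}
Let $\Omega\subset W_1\oplus W_2$ be the open subset where $x_1x_2$, $x_1y_2$, $y_1x_2$ and $y_1y_2$ are linearly independent. It is stable under $\SL_2^3$. It contains the points with $x_1=x_2=(1,1,0,0)$ and $y_i=(0,0,v_i,0)$ for independent $v_1,v_2$, so it is non-empty. Over $\Omega$, the equations of $\Sigma$ impose three independent linear conditions on each of $x_3$ and $y_3$, and these force neither $\alpha$ nor $\beta$ to vanish. The part of $\Sigma$ above $\Omega$ is thus a non-empty open subset of a vector bundle over $\Omega$. It is dense in $\Sigma$ by Lemma~\ref{lem:slice}\eqref{sl3}, which then gives the statement.
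\end{proof}

\subsection{Invariants of $\Spin_8$}
Consider the $\Spin_8$-invariant functions
\begin{gather*}
a_i=q(x_i),\qquad b_i=q(y_i),\qquad m_i=\langle x_i,y_i\rangle,\qquad\kappa_i=\langle x_jy_l,\,y_jx_l\rangle,\\
B=-t(x_2y_3,\,x_3y_1,\,x_1y_2),\qquad B'=-t(y_2x_3,\,y_3x_1,\,y_1x_2).
\end{gather*}
We abbreviate
\begin{gather*}
a=a_1a_2a_3,\qquad b=b_1b_2b_3,\qquad m=m_1m_2m_3,\qquad n_i=a_ib_i,\qquad\theta=m-\sum_im_i\kappa_i,\\
R=\kappa_1\kappa_2\kappa_3+\sum_i\bigl(n_i\kappa_i^2-n_i\kappa_im_jm_l+n_jn_lm_i^2\bigr).
\end{gather*}

\begin{proposition}\label{prop:spin}
The action of $\Spin_8$ on $\Sigma$ is generically free. The field $\kk(\Sigma)^{\Spin_8}$ is generated by $B$ and the fourteen algebraically independent functions $a_i,b_i,m_i,\kappa_i,\alpha,\beta$. On $\Sigma$ we have
\begin{equation}\label{eq:quadratic}
B+B'=\alpha\beta-\theta,\qquad BB'=a\beta^2+b\alpha^2-4ab+R.
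\end{equation}
\end{proposition}

\begin{proof}
Let $\Sigma'\subset\Sigma$ be the subscheme where $(x_1,x_2,x_3)\in D^\circ$. On $\Sigma'$ we write
\begin{gather*}
x_i=(s_i,s_i',0,0),\qquad y_i=(p_i,p_i',v_i,v_i'),\\
P=\det(v_1',v_2',v_3'),\qquad Q=-\det(v_1,v_2,v_3).
\end{gather*}
Let $g$ be the $3\times3$ matrix with entries $g_{cd}=v_c\cdot v_d'$. Then
\[
a_i=s_is_i',\qquad a=ss',\qquad\alpha=s+s',\qquad\delta^2=\alpha^2-4a,\qquad PQ=-\det g.
\]

\smallskip
\noindent\emph{Step 1: coordinates on $\Sigma'$.}
The three equations of $\Sigma$ that involve a single $y_i$ read $p_is_js_l+p_i's_j's_l'=0$. As $m_i=s_ip_i'+s_i'p_i$, they are equivalent to
\[
p_i=-s's_i\lambda_i,\qquad p_i'=ss_i'\lambda_i,\qquad\text{where }\lambda_i=\frac{m_i}{a_i\delta}.
\]
Put
\[
L_i=aa_i\lambda_i^2=\frac{a_ja_lm_i^2}{\delta^2},\qquad M_i=a\lambda_j\lambda_l=\frac{a_im_jm_l}{\delta^2}.
\]
The other three equations become $s_ig_{jl}+s_i'g_{lj}=-\alpha M_i$. Hence there are unique functions $\gamma_i$ such that
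\begin{equation}\label{eq:g}
g_{ii}=-b_i-L_i,\qquad s_ig_{jl}=\gamma_i-sM_i,\qquad s_i'g_{lj}=-\gamma_i-s'M_i .
\end{equation}
From \eqref{eq:t} we read off
\begin{equation}\label{eq:prod}
x_jy_l=(s_j'p_l',\ s_jp_l,\ -s_jv_l,\ -s_j'v_l'),\qquad y_jx_l=(s_l'p_j',\ s_lp_j,\ -s_l'v_j,\ -s_lv_j').
\end{equation}
This gives $a_i\kappa_i=-2aM_i-ss_i'g_{lj}-s's_ig_{jl}=\delta\gamma_i$, that is, $\gamma_i=a_i\kappa_i/\delta$. We also get
\begin{equation}\label{eq:beta}
\beta=a\alpha\delta\lambda_1\lambda_2\lambda_3-\alpha\sum_i\lambda_i\gamma_i+P+Q=\frac{\alpha\theta}{\delta^2}+P+Q .
\end{equation}

Where $Q\neq0$, the $v_i'$ are determined by the $v_i$ and by $g$. So the functions
\begin{equation}\label{eq:coords}
s_i,\ s_i',\ m_i,\ \kappa_i,\ b_i,\ v_i\qquad(i=1,2,3)
\end{equation}
identify $\Sigma'\cap\{Q\neq0\}$ with the open subset $a\delta\alpha\beta Q\neq0$ of $\A^{24}$. This subset is non-empty, because $\beta=\alpha\theta/\delta^2-(\det g)/Q+Q$ depends non-trivially on $Q$. Its closure in $\Sigma'$ is stable under $M^\circ$. It is also stable under $\iota$, which exchanges $P$ and $Q$, since $\det g$ does not vanish identically. By Lemmas~\ref{lem:D} and~\ref{lem:slice}\eqref{sl3}, the scheme $\Sigma'$ is geometrically irreducible and is an $M$-slice of $\Sigma$. In particular, it suffices to check \eqref{eq:quadratic} on $\Sigma'$.

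\smallskip
\noindent\emph{Step 2: the determinant of $g$.}
By \eqref{eq:g},
\begin{align*}
\det g={}&-\prod_i(b_i+L_i)+\sum_i\frac{b_i+L_i}{a_i}\bigl(-\gamma_i^2+\delta\gamma_iM_i+aM_i^2\bigr)\\
&-\frac{\delta}{a}\gamma_1\gamma_2\gamma_3-2\sum_i\gamma_j\gamma_lM_i+\delta\sum_i\gamma_iM_jM_l-(s^2+s'^2)M_1M_2M_3 .
\end{align*}
Since $aM_i^2=a_iL_jL_l$, the terms that contain some $b_i$ add up to $-b-(R-\kappa_1\kappa_2\kappa_3)/\delta^2$. The remaining terms of degree $0$, $1$, $2$ and $3$ in the $\kappa_i$ add up respectively to
\[
-\frac{am^2}{\delta^4},\qquad\frac{2am}{\delta^4}\sum_im_i\kappa_i,\qquad-\frac{a}{\delta^4}\Bigl(\sum_im_i\kappa_i\Bigr)^2,\qquad-\frac{\kappa_1\kappa_2\kappa_3}{\delta^2}.
\]
Put $c=\theta/\delta^2$. Together with \eqref{eq:beta}, we have shown that
\begin{equation}\label{eq:PQ}
P+Q=\beta-\alpha c,\qquad PQ=b+\frac{R}{\delta^2}+ac^2 .
\end{equation}

\smallskip
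\noindent\emph{Step 3: the quadratic equation.}
Substituting \eqref{eq:prod} into \eqref{eq:t} gives
\[
-B=a^2\delta\lambda_1\lambda_2\lambda_3+a\sum_i\lambda_i(s_ig_{jl}-s_i'g_{lj})-s'P-sQ .
\]
The first term is $am/\delta^2$, and $\lambda_i(s_ig_{jl}-s_i'g_{lj})=(2m_i\kappa_i-m)/\delta^2$ by \eqref{eq:g}. This proves the first of the formulas
\begin{equation}\label{eq:B}
B=s'P+sQ+2ac,\qquad B'=sP+s'Q+2ac .
\end{equation}
The second follows by applying \eqref{eq:transp}, which preserves $\Sigma'$, exchanges $B$ with $B'$ and $s$ with $s'$, and fixes $P$, $Q$, $a$ and $c$. Now \eqref{eq:PQ} and $\delta^2=\alpha^2-4a$ yield
\begin{align*}
B+B'&=\alpha(\beta-\alpha c)+4ac=\alpha\beta-\theta,\\
BB'&=a(P+Q)^2+\delta^2PQ+2a\alpha c\,(P+Q)+4a^2c^2=a\beta^2+\delta^2b+R,
\end{align*}
which is \eqref{eq:quadratic}.

\smallskip
\noindent\emph{Step 4: the field of invariants.}
By \eqref{eq:M}, the group $M^\circ$ fixes $a_i$, $s$, $m_i$, $\kappa_i$, $b_i$ and $Q$. In the coordinates \eqref{eq:coords}, a fibre of these fourteen functions consists of the choices of $(s_1,s_2)\in\mathbb{G}_m^2$ and of a basis $(v_1,v_2,v_3)$ with given determinant. Such a fibre is an $M^\circ$-torsor. So $M^\circ$ acts generically freely on $\Sigma'$, with field of invariants
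\[
F'=\kk(a_i,b_i,m_i,\kappa_i,s,Q)
\]
of transcendence degree $14$. As $\iota(s)=s'$, the group $M$ acts generically freely too, and $\kk(\Sigma')^M$ has index $2$ in $F'$. This subfield contains $F=\kk(a_i,b_i,m_i,\kappa_i,\alpha,\beta,B)$. The linear equations for $P$ and $Q$ in \eqref{eq:PQ} and \eqref{eq:B} show that $F'=F(s)$, and we have $s^2-\alpha s+a=0$. Therefore $\kk(\Sigma')^M=F$. By \eqref{eq:quadratic}, $B$ is algebraic over the other fourteen generators, so these are algebraically independent. We conclude by Lemma~\ref{lem:slice}\eqref{sl2}.
\end{proof}

\subsection{A symmetric change of variables}
Let $E=\kk(\Sigma)^{\Spin_8\times T}$. The functions $n_i,m_i,\kappa_i,B,B'$ lie in $E$, and so do
\[
\nu=\alpha\beta,\qquad\zeta=\frac{a\beta}{\alpha},\qquad\zeta'=\frac{b\alpha}{\beta},\qquad\omega=\zeta-\zeta'.
\]
Note that $\zeta\zeta'=n_1n_2n_3$. We define further elements of $E$ by
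\begin{gather*}
f_i=\frac1\omega\Bigl(\kappa_i-\frac{\zeta'm_i}{n_i}\Bigr),\qquad f_i'=\frac1\omega\Bigl(\kappa_i-\frac{\zeta m_i}{n_i}\Bigr),\\
r_i=-n_if_if_i',\qquad\xi=\zeta f_1f_2f_3,\qquad\xi'=-\zeta'f_1'f_2'f_3',\\
u=\frac{\zeta+\zeta'-B}{\omega},\qquad u'=\frac{\zeta+\zeta'-B'}{\omega}.
\end{gather*}
By the algebraic independence in Proposition~\ref{prop:spin}, the elements $\omega$, $f_i$ and $f_i'$ are non-zero.

\begin{proposition}\label{prop:E}
We have
\begin{equation}\label{eq:fivefold}
\xi\xi'=r_1r_2r_3,\qquad uu'=1-r_1-r_2-r_3+\xi+\xi'.
\end{equation}
The eleven functions $r_i,\xi,u,f_i,f_i'$ are algebraically independent and generate $E$.
\end{proposition}

\begin{proof}
The first identity follows from $\zeta\zeta'=n_1n_2n_3$. For the second, put $z=\zeta+\zeta'$. Then $a\beta^2+b\alpha^2=\nu z$ and $z^2-4ab=\omega^2$, so \eqref{eq:quadratic} gives
\begin{equation}\label{eq:fricke}
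\omega^2uu'=z^2-(\nu-\theta)z+\nu z-4ab+R=\omega^2+\theta z+R .
\end{equation}
On the other hand, expanding the definitions gives
\begin{align*}
-\omega^2\sum_ir_i&=\sum_i\bigl(n_i\kappa_i^2-z\,m_i\kappa_i+n_jn_lm_i^2\bigr),\\
\omega^2(\xi+\xi')&=\kappa_1\kappa_2\kappa_3-\sum_in_i\kappa_im_jm_l+zm .
\end{align*}
The sum of these two expressions is $\theta z+R$, which proves \eqref{eq:fivefold}. Also $u\neq0$, because $\kappa_1\kappa_2\kappa_3$ occurs in \eqref{eq:fricke}.

Let $E_1=\kk(n_i,m_i,\kappa_i,\nu,\zeta,B)\subset E$. Then $\kk(\Sigma)^{\Spin_8}=E_1(a_1,a_2,\alpha)$, since $\beta=\nu/\alpha$, $a=\zeta\alpha/\beta$ and $b_i=n_i/a_i$. The torus $T$ multiplies $a_1$, $a_2$ and $\alpha$ by the independent characters
\begin{equation}\label{eq:chars}
t_1^2,\qquad t_2^2,\qquad t_1t_2t_3 .
\end{equation}
Hence $E=E_1$, and this field has transcendence degree $11$.

It remains to recover the generators of $E_1$ from the eleven given functions. We obtain $\xi'$ and $u'$ from \eqref{eq:fivefold}, and then successively
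\begin{gather*}
n_i=-\frac{r_i}{f_if_i'},\qquad\zeta=\frac{\xi}{f_1f_2f_3},\qquad\zeta'=-\frac{\xi'}{f_1'f_2'f_3'},\qquad m_i=n_i(f_i-f_i'),\\
\kappa_i=\omega f_i+\frac{\zeta'm_i}{n_i},\qquad B=z-\omega u,\qquad B'=z-\omega u',\qquad\nu=B+B'+\theta.\qedhere
\end{gather*}
\end{proof}

\begin{remark}
The right-hand side of \eqref{eq:fricke} is $z^2+\theta z+R-4n_1n_2n_3$. This is the Fricke polynomial: it vanishes when $m_i$, $n_i$, $\kappa_i$ and $z$ are replaced by $\operatorname{tr}X_i$, $\det X_i$, $\operatorname{tr}X_jX_l$ and $\operatorname{tr}X_1X_2X_3$ for three $2\times2$ matrices $X_i$. The variables $f_i,f_i'$ come from a determinantal representation of the corresponding cubic surface. We do not need these facts.
\end{remark}

The automorphisms $w$, $\tilde\sigma$ and $d=(d_1,d_2,d_3)$ of $W$ preserve $\Sigma$ and normalise $\Spin_8\times T$, so they act on $E$. In the case of $d$, this is after extending scalars to $\kb$.

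\begin{lemma}\label{lem:action}
\begin{enumerate}
\item The element $w$ fixes each $r_i$, and acts by $\xi\leftrightarrow\xi'$, $u\leftrightarrow-u'$ and $f_i\leftrightarrow f_i'$.
\item The element $\tilde\sigma$ permutes the indices of the $r_i,f_i,f_i'$ and fixes $\xi$. It fixes $u$ if $\sigma$ is even, and exchanges $u$ and $u'$ if $\sigma$ is odd.
\item The element $d$ fixes $r_i$, $\xi$ and $u$, and multiplies $f_i$ and $f_i'$ by $d_i^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution $(x_i,y_i)\mapsto(y_i,-x_i)$ fixes $\kappa_i$ and acts by
\[
a_i\leftrightarrow b_i,\qquad m_i\mapsto-m_i,\qquad(\alpha,\beta)\mapsto(\beta,-\alpha),\qquad B\leftrightarrow-B'.
\]
So it exchanges $\zeta$ with $-\zeta'$ and fixes $\omega$, which gives (1). The element $\tilde\sigma$ permutes the indices of $a_i,b_i,m_i,\kappa_i$ and fixes $\alpha$ and $\beta$. It fixes or exchanges $B$ and $B'$ according to the parity of $\sigma$, which gives (2). Finally, $d$ multiplies $m_i$ by $d_i^2$, $n_i$ by $d_i^4$, $\kappa_i$ by $d_j^2d_l^2$, and each of $\zeta,\zeta',B$ by $(d_1d_2d_3)^2$. This gives (3).
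\end{proof}

\section{Rationality of the quotients}\label{s:rationality}

\subsection{The fivefold}
Let $E_0=\kk(r_1,r_2,r_3,\xi,u)\subset E$ be the function field of the fivefold \eqref{eq:fivefold}. By Lemma~\ref{lem:action}, the $\tilde\sigma$ and $w$ generate a group $\Gamma_0\simeq\Sy\times\Z/2$ of automorphisms of $E_0$.

\begin{proposition}\label{prop:fivefold}
The field $E_0^{\Gamma_0}$ is purely transcendental of degree $5$ over $\kk$.
\end{proposition}

\begin{proof}
The group $\Gamma_0$ acts faithfully on $A=\kk(r_1,r_2,r_3,\xi)$, and $A^{\Gamma_0}=\kk(c_1,c_2,c_3,\tau)$. Here the $c_i$ are the elementary symmetric polynomials in $r_1,r_2,r_3$, and $\tau=\xi+\xi'$. In these terms,
\[
\xi\xi'=c_3,\qquad uu'=\ell:=1-c_1+\tau .
\]
We look for a pencil of cubic polynomials along which $c_1$ is constant, while $c_3$ and the class of the discriminant vary linearly. More precisely, we claim that there are $\gamma,\pi\in\kk(c_1,c_2,c_3)$ and $\vartheta\in\kk(r_1,r_2,r_3)$ with the following properties, where $K=\kk(c_1,\gamma,\tau)$.
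\begin{enumerate}
\item[(a)] We have $A^{\Gamma_0}=K(\pi)$, and $c_3$ is a polynomial of degree one in $\pi$ over $K$.
\item[(b)] The element $\vartheta$ is fixed by the even permutations.
\item[(c)] If $\operatorname{char}\kk\neq2$, then transpositions send $\vartheta$ to $-\vartheta$, and $\vartheta^2$ is a polynomial of degree one in $\pi$ over $K$.
\item[(d)] If $\operatorname{char}\kk=2$, then transpositions send $\vartheta$ to $\vartheta+1$, and $\vartheta^2+\vartheta=\pi/\gamma^2+1$.
\end{enumerate}

If $\operatorname{char}\kk=3$, take $\gamma=c_2$, $\pi=c_3$ and $\vartheta=\prod_i(r_j-r_l)$. Then $\vartheta^2=c_1^2\gamma^2-\gamma^3-c_1^3\pi$. If $\operatorname{char}\kk\neq3$, put $\bar r_i=r_i-c_1/3$, and define $\pi$ and $\gamma$ by the identity of polynomials in $\mathsf{x}$
\[
\prod_i(\mathsf{x}-\bar r_i)=\mathsf{x}^3+\pi\mathsf{x}+\pi\gamma .
\]
Then $c_3=(c_1/3)^3+\pi(c_1/3-\gamma)$, which gives (a). If $\operatorname{char}\kk\neq2,3$, the element $\vartheta=\pi^{-1}\prod_i(r_j-r_l)$ satisfies $\vartheta^2=-4\pi-27\gamma^2$. If $\operatorname{char}\kk=2$, the elements $\sum_i\bar r_i^2\bar r_j$ and $\sum_i\bar r_i^2\bar r_l$ have sum $\pi\gamma$ and product $\pi^3+\pi^2\gamma^2$, so we may take $\vartheta=(\pi\gamma)^{-1}\sum_i\bar r_i^2\bar r_j$. The claim is proved. Note that $\ell\in K$.

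Suppose that $\operatorname{char}\kk\neq2$, and put
\[
X=\frac{u+u'}{\xi-\xi'},\qquad Z=\frac{u-u'}{\vartheta}.
\]
These elements are $\Gamma_0$-invariant by Lemma~\ref{lem:action}, and $E_0=A(X,Z)$. Comparing degrees, we get $E_0^{\Gamma_0}=K(\pi,X,Z)$. Moreover,
\[
(\tau^2-4c_3)X^2-\vartheta^2Z^2=4\ell .
\]
This is a linear equation for $\pi$, and the coefficient of $\pi$ has the form $\epsilon X^2+\epsilon'Z^2$ with $\epsilon,\epsilon'\in K^\times$. It is non-zero, for otherwise $u/u'=u^2/\ell$ would be algebraic over $A$. Hence $\pi\in K(X,Z)$.

Suppose that $\operatorname{char}\kk=2$, and put
\[
X=u+u',\qquad Z=\frac uX+\frac\xi\tau+\vartheta .
\]
The element $w$ adds $1$ to each of the first two summands of $Z$, and a transposition adds $1$ to the first and to the third. So $X$ and $Z$ are invariant, and as before $E_0^{\Gamma_0}=K(\pi,X,Z)$. Now
\[
Z^2+Z=\frac{\ell}{X^2}+\frac{c_3}{\tau^2}+\frac{\pi}{\gamma^2}+1 .
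\]
This is a linear equation for $\pi$, with non-zero coefficient $(c_1+\gamma)/\tau^2+1/\gamma^2$. Again $\pi\in K(X,Z)$.

In both cases $E_0^{\Gamma_0}=\kk(c_1,\gamma,\tau,X,Z)$. As this field has transcendence degree $5$, it is purely transcendental.
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{thm:W}
The action of $H$ on $W$ is generically free, and $\kk(W)^H$ is purely transcendental of degree $11$ over $\kk$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:Sigma} and~\ref{lem:slice}\eqref{sl2}, restriction to $\Sigma$ identifies $\kk(W)^{H^\circ}$ with $E^w$.

The stabiliser in $\widetilde H$ of a general point of $\Sigma$ lies in $\Spin_8\times N$. As $w$ acts non-trivially on $E$, it lies in $\Spin_8\times T$. Its image in $T$ is killed by the characters \eqref{eq:chars}, whose common kernel is the image of $\mu$. Its intersection with $\Spin_8$ is trivial by Proposition~\ref{prop:spin}. So this stabiliser is $\mu$, and $H^\circ$ acts generically freely on $W$.

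For each $\sigma\in\Sy$, choose $h_\sigma\in H(\kk)$ over $\sigma$, and write its action on $W$ as $h^\circ d\,\tilde\sigma$ by Lemma~\ref{lem:H}. Let $\varphi_\sigma$ be the automorphism of $E\otimes_\kk\kb$ induced by $d\,\tilde\sigma$. It agrees with $h_\sigma$ on $E^w$. By Lemma~\ref{lem:action}, it acts on $E_0$ as $\tilde\sigma$, and it sends each pair $(f_i,f_i')$ to a scalar multiple of one of these pairs. The scalars lie in $\kk$, because $f_i+f_i'$ is a non-zero element of $E^w$ and $h_\sigma$ is defined over $\kk$. So $\varphi_\sigma$ preserves $E$. We also see that $H/H^\circ$ permutes the $r_i\in E^w$ faithfully, and hence that $H$ acts generically freely on $W$.

Let $\Gamma\subset\operatorname{Aut}(E/\kk)$ be generated by $w$ and the $\varphi_\sigma$. Its fixed field is $\kk(W)^H$, which has index $12$ in $E$. So $\Gamma$ has order $12$, and its restriction to $E_0$ is an isomorphism onto $\Gamma_0$. By Proposition~\ref{prop:E}, the field $E$ is obtained from $E_0$ by adjoining the six independent variables $f_i,f_i'$, on which $\Gamma$ acts linearly. By Lemma~\ref{lem:noname}\eqref{nn2}, $E^\Gamma$ is purely transcendental of degree $6$ over $E_0^{\Gamma_0}$. We conclude by Proposition~\ref{prop:fivefold}.
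\end{proof}

\begin{theorem}\label{thm:main}
For every representation $U$ of $G$, the action of $G$ on $V^{\oplus3}\oplus U$ is generically free, and $\kk(V^{\oplus3}\oplus U)^G$ is purely transcendental over $\kk$. In particular, $BG$ is stably rational.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:E7slice} and Lemma~\ref{lem:slice}\eqref{sl3}, the variety $Y\times V\times U$ is an $H$-slice of $V^{\oplus3}\oplus U$. It is a dense open subset of the representation $W\oplus V_0^{\oplus3}\oplus U$ of $H$. The statement now follows from Lemma~\ref{lem:slice}\eqref{sl2}, Theorem~\ref{thm:W} and Lemma~\ref{lem:noname}\eqref{nn1}.
\end{proof}

\begin{remark}
Twisting a group and its representation by a torsor under that group does not change the quotient. Theorem~A therefore also holds for the twists of $G$ by $G$-torsors, that is, for all simply connected groups of type $E_7$ whose $56$-dimensional representation is defined over $\kk$.
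\end{remark}

\section{Applications to torsors}\label{s:applications}

We finish by deducing Theorem~C and its consequences, using the standard twisting argument (compare \cite{BF03,LM17,Mer20}).

\begin{theorem}\label{thm:generic}
There are a dense open subset $S\subset\A^{11}_\kk$ and a $G$-torsor $\mathcal{T}\to S$ with the following property. For every infinite field $K\supset\kk$ and every $G$-torsor $\mathcal{P}$ over $K$, the points $x\in S(K)$ with $\mathcal{T}_x\simeq\mathcal{P}$ are Zariski dense in $S_K$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:W}, some dense open subset $W^\circ\subset W$ is an $H$-torsor over a dense open subset $S\subset\A^{11}_\kk$. Let $\mathcal{T}$ be the induced $G$-torsor.

The twist of $V^{\oplus2}$ by $\mathcal{P}$ is a vector space over the infinite field $K$. So the twist of its open subset $G\times^HY$ has a $K$-point, and hence so does the twist of $G/H$. This means that $\mathcal{P}$ is induced by an $H$-torsor $\mathcal{Q}$.

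The twist of $W^\circ$ by $\mathcal{Q}$ is a dense open subset of a $K$-vector space, and it surjects onto $S_K$. Its $K$-points therefore have dense image in $S_K$. Each of them is an equivariant morphism $\mathcal{Q}\to W^\circ_K$, which identifies $\mathcal{Q}$ with the fibre of $W^\circ\to S$ over the image point.
\end{proof}

\begin{corollary}\label{cor:lift}
\begin{enumerate}
\item For every local $\kk$-algebra $\mathcal{O}$ with residue field $K$, the map $H^1(\mathcal{O},G)\to H^1(K,G)$ is surjective.
\item Let $K\supset\kk$ be a field, and let $K_1,\dots,K_n$ be its completions at pairwise inequivalent non-trivial absolute values. Then $H^1(K,G)\to\prod_{r=1}^nH^1(K_r,G)$ is surjective.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the set $H^1(K,G)$ is trivial when $K$ is finite, by Lang's theorem. When $K$ is infinite, every $G$-torsor over $K$ is a fibre $\mathcal{T}_x$. Any lift of the eleven coordinates of $x$ to $\mathcal{O}$ is a point of $S(\mathcal{O})$, and it gives the required torsor.

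In (2), write the given torsors as $\mathcal{P}_r\simeq\mathcal{T}_{x_r}$ with $x_r\in S(K_r)$. The scheme of isomorphisms between $\mathcal{T}$ and the constant family $\mathcal{P}_r$ is smooth over $S_{K_r}$. By the implicit function theorem, $\mathcal{T}_x\simeq\mathcal{P}_r$ for all $x\in S(K_r)$ close to $x_r$. Weak approximation on $\A^{11}$ provides a point of $S(K)$ which is close to every $x_r$.
\end{proof}

\end{document}
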